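\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\P{\mathbb P}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\n{\nabla}
\def\b{\bar}
\def\ep{\varepsilon}
\def\vp{\varphi}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\B{\mathcal B}
\def\Re{\operatorname{Re}}
\def\ev{\operatorname{ev}}

\begin{document}

\title{A Frankel theorem for compact almost K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Frankel conjecture to symplectic manifolds. A compact almost K\"ahler manifold whose bisectional curvature satisfies $R(x,Jx,Jy,y)>\frac12(|(\n_xJ)y|^2+|(\n_yJ)x|^2)$ is symplectomorphic to $\P^n$. In particular, this holds in every dimension if the sectional curvature is pointwise strictly $2/11$-pinched.
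\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

The Frankel conjecture, proved by Mori \cite{Mori} and by Siu and Yau \cite{SY}, identifies $\P^n$ as the only compact K\"ahler manifold with positive bisectional curvature. The curvature assumption was later weakened to positive orthogonal bisectional curvature by Chen \cite{Chen} and Gu--Zhang \cite{GZ}. Feng, Liu and Wan \cite{FLW} recovered that result by the Siu--Yau method, using the positivity of the tangent bundle along rational curves. All these proofs need an integrable complex structure. Since the work of Gromov \cite{Gro}, however, rational curves make sense on every symplectic manifold, and one may ask whether positive curvature singles out $\P^n$ among symplectic manifolds. In real dimension four Seiberg--Witten theory is available, and Kim \cite{Kim} showed that a compact almost K\"ahler four-manifold with positive sectional curvature is diffeomorphic to $\P^2$. We know of no such result in higher dimensions.

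Recall that $(M,\omega,J,g)$ is \emph{almost K\"ahler} if $\omega$ is a symplectic form, $J$ is a compatible almost complex structure, and $g=\omega(\cdot,J\cdot)$. We write $\n$ and $R$ for the Levi-Civita connection of $g$ and its curvature. Manifolds are connected and without boundary.

\begin{thm}\label{main}
Let $(M,\omega,J,g)$ be a compact almost K\"ahler manifold of real dimension $2n\ge4$. Suppose that
\begin{equation}\label{hyp}
R(x,Jx,Jy,y)>\tfrac12\left(|(\n_xJ)y|^2+|(\n_yJ)x|^2\right)
\end{equation}
for all nonzero tangent vectors $x,y$ at the same point. Then $(M,\omega)$ is symplectomorphic to $(\P^n,c\,\omega_{FS})$ for some $c>0$.
\end{thm}

When $J$ is integrable, (\ref{hyp}) is exactly the positivity of the bisectional curvature. The condition is open, so it has non-integrable solutions. It puts no upper bound on the curvature or on the derivative of the Nijenhuis tensor. It also follows from a hypothesis on the metric alone.

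\begin{thm}\label{pinch}
Let $(M,\omega,J,g)$ be a compact almost K\"ahler manifold of real dimension $2n\ge4$ whose sectional curvatures satisfy $K_{\min}>\frac2{11}K_{\max}$ at each point. Then $(M,\omega)$ is symplectomorphic to $(\P^n,c\,\omega_{FS})$ for some $c>0$.
\end{thm}

For comparison, the classification of pinched Riemannian manifolds by Brendle--Schoen \cite{BS} and Petersen--Tao \cite{PT} reaches the constant $\frac14-\ep(n)$, where $\ep(n)$ is not explicit. We do not claim that $\frac2{11}$ is optimal. We also leave open whether the right side of (\ref{hyp}) can be dropped, and whether it is enough to assume (\ref{hyp}) for complex orthogonal pairs, as in \cite{FLW}.

Three steps of the classical argument need substitutes: the existence of a sphere, the upper bound for its degree, and the recognition of $\P^n$. All three come from one $L^2$ estimate for the real-linear Cauchy--Riemann operator. This estimate follows H\"ormander's method \cite{Hor} and plays the role of \cite[Lemma 2.2]{FLW}.

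We obtain spheres from an extremal problem for discs. The idea of producing an entire curve of finite area by deforming discs is due to Du, Guo and Xie \cite{DGX} for Fano manifolds, and the rescaling is Brody's \cite{Bro}. Their argument uses a projective embedding and second variations in holomorphic families, while ours uses only first variations.

The same estimate makes certain spaces of spheres symplectic. Symplectic forms on spaces of curves, defined by integrating $\omega$, were studied in \cite{CKP}; we use a family of singular weights. One weight replaces Mori's bend-and-break, and the others deform $\omega$ to $\omega_{FS}$.

The paper is organized as follows. Section 1 contains the $L^2$ estimate. In Section 2 we construct a pseudoholomorphic sphere. In Section 3 we show that the spheres of least area behave like lines, and obtain a diffeomorphism with $\P^n$. Section 4 completes the proofs of Theorems \ref{main} and \ref{pinch}.

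\section{Linear Estimates along Pseudoholomorphic Curves}

In this section we compute the linearized Cauchy--Riemann operator and then prove the estimate on which the rest depends.

Our conventions are $R(x,y)=[\n_x,\n_y]-\n_{[x,y]}$ and $R(x,y,z,w)=g(R(x,y)z,w)$. Extend all tensors complex linearly, write $TM\otimes\C=T'\oplus T''$, and put $\langle X,Y\rangle=g(X,\b Y)$. A vector $V\in T'$ represents the real vector $V+\b V$, and
\[
\omega(V+\b V,W+\b W)=2\Re\langle iV,W\rangle .
\]
For sections $X,Y,Z$ of $T'$, let $\beta_XY$ be the $T''$-part of $\n_XY$, and set
\[
B(X,Y,Z)=g(\n_XY,Z)=g(\beta_XY,Z).
\]
This is a tensor, skew in $Y,Z$. For any complex vector $U$ we have $g((\n_UJ)Y,Z)=2i\,g(\n_UY,Z)$ and $g((\n_UJ)Y,\b Z)=0$. Hence $d\omega=0$ says that
\begin{equation}\label{ak}
\n_{\b X}Y\in T',\qquad B(X,Y,Z)+B(Y,Z,X)+B(Z,X,Y)=0 .
\end{equation}
Let $\n^c$ be the unitary connection on $T'$ obtained by projecting $\n$. By (\ref{ak}) and the Gauss equation, its curvature satisfies
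\begin{equation}\label{gauss}
\langle R^c(X,\b X)Y,Y\rangle=R(X,\b X,Y,\b Y)-|\beta_XY|^2 .
\end{equation}

\begin{defn}
The \emph{corrected bisectional curvature} of $X,Y\in T'$ is
\[
\B(X,Y)=R(X,\b X,Y,\b Y)-|\beta_XY|^2-|\beta_YX|^2 .
\]
\end{defn}

If $X=(x-iJx)/\sqrt2$ and $Y=(y-iJy)/\sqrt2$, then $R(X,\b X,Y,\b Y)=R(x,Jx,Jy,y)$ and $|(\n_xJ)y|^2=2|\beta_XY|^2$. So (\ref{hyp}) is equivalent to
\begin{equation}\label{kappa}
\B(X,Y)\ge\kappa|X|^2|Y|^2\quad\text{for some }\kappa>0 .
\end{equation}
We assume (\ref{kappa}) from now until the proof of Theorem \ref{pinch}.

Let $\Sigma\subset\C$ be a domain with Lebesgue measure $dm$, and let $u:\Sigma\to M$ be $J$-holomorphic. This means that $X=u'=\partial u/\partial z$ lies in $T'$. Then $u^*\omega=2|X|^2dm$. By (\ref{ak}), $\n_{\b z}X=\n_z\b X$ lies in $T'\cap T''$, so it vanishes.

The Cauchy--Riemann equation reads $g(u_{\b z},\b\eta)=0$ for all $\eta\in T'$. Its derivative in the direction $V+\b V$ is
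\[
\langle\n^c_{\b z}V,\eta\rangle+\overline{B(X,V,\eta)}+\overline{B(V,\eta,X)} .
\]
By (\ref{ak}), the linearized operator on sections of $u^*T'$ is therefore
\begin{equation}\label{D}
DV=\n^c_{\b z}V+AV,\qquad \langle AV,\eta\rangle=-\overline{B(\eta,X,V)} .
\end{equation}
The operator $V\mapsto DV\,d\b z$ does not depend on the coordinate. Since $AX=0$, we have $D(fX)=f_{\b z}X$ for every function $f$.

An $L^2$ solution of $DV=0$ on a punctured disc extends smoothly over the puncture. Indeed, cut-off functions with $\|d\chi\|_{L^2}\to0$ show that it is a weak solution on the whole disc. We use this without further comment.

For a smooth real function $\vp$ on $\Sigma$, let $L^2_\vp$ carry the real inner product $(V,W)_\vp=\Re\int\langle V,W\rangle e^{-\vp}dm$. Write $\Delta$ for the unit disc. The main result of this section is the following.

\begin{thm}\label{lin}
Suppose that
\begin{equation}\label{wt}
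\vp_{z\b z}\ge-\tfrac\kappa2|X|^2 .
\end{equation}
Then the following hold, with $C$ depending only on $M$.
\begin{enumerate}
\item If $|h|\le f|X|$ with $f\in L^2_\vp$, then $DV=h$ has a solution with $\|V\|_\vp\le C\|f\|_\vp$.
\item If $\Sigma=\Delta$, then $D$ has a real-linear right inverse $G$ with $\|Gh\|_0\le C\|(1-|z|)h\|_0$.
\item The skew form $(iV,W)_\vp$ is nondegenerate on $\mathcal K=\{V\in L^2_\vp:DV=0\}$.
\end{enumerate}
\end{thm}

\begin{proof}
The formal adjoint of $D$ is $D^*=\delta+A^*$, where
\[
\delta\eta=-\n^c_z\eta+\vp_z\eta,\qquad\langle V,A^*\eta\rangle=-B(\eta,X,V).
\]
Thus $A^*$ is antilinear and $|A^*\eta|=|\beta_\eta X|$. Moreover $[\n^c_{\b z},\delta]=R^c(X,\b X)+\vp_{z\b z}$. For $\eta\in C_c^\infty$, integration by parts and (\ref{gauss}) give
\begin{equation}\label{boch}
\begin{split}
\|\delta\eta\|_\vp^2-\|A^*\eta\|_\vp^2
&=\|\n^c_{\b z}\eta\|_\vp^2+\int\left(\B(X,\eta)+\vp_{z\b z}|\eta|^2\right)e^{-\vp}dm\\
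&\ge\|\n^c_{\b z}\eta\|_\vp^2+\tfrac\kappa2\big\||X|\eta\big\|_\vp^2 .
\end{split}
\end{equation}
Since $|A^*\eta|\le C|X||\eta|$, there is a constant $\vartheta<1$ such that $\|A^*\eta\|_\vp\le\vartheta\|\delta\eta\|_\vp$. Hence
\begin{equation}\label{equiv}
(1-\vartheta)\|\delta\eta\|_\vp\le\|(\delta\pm A^*)\eta\|_\vp\le2\|\delta\eta\|_\vp .
\end{equation}

(1) We have $|(h,\eta)_\vp|\le C\|f\|_\vp\|D^*\eta\|_\vp$, and the Riesz representation theorem applies.

(2) For $\vp=0$ we have $\delta=-\n^c_z$, so (\ref{boch}) and (\ref{equiv}) bound the full derivative $\|\n^c\eta\|_0$ by $C\|D^*\eta\|_0$. Hardy's inequality for $|\eta|$ gives $\|\eta/(1-|z|)\|_0\le C\|D^*\eta\|_0$. Argue as in (1), and let $Gh$ be the solution of least norm.

(3) The orthogonal complement of $\mathcal K$ is the closure of $D^*C_c^\infty$. Suppose that $V\in\mathcal K$ and $iV\perp\mathcal K$. Then $iV=\lim D^*\eta_k$. Put $\xi_k=-i\eta_k$. Because $A^*$ is antilinear, $V=\lim(\delta-A^*)\xi_k$. As $V\perp D^*\xi_k$,
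\begin{align*}
(1-\vartheta^2)\|\delta\xi_k\|_\vp^2&\le\big((\delta-A^*)\xi_k,(\delta+A^*)\xi_k\big)_\vp\\
&\le2\|(\delta-A^*)\xi_k-V\|_\vp\,\|\delta\xi_k\|_\vp .
\end{align*}
So $\delta\xi_k\to0$, and $V=0$ by (\ref{equiv}).
\end{proof}

\section{Existence of Pseudoholomorphic Spheres}

In this section we show that $M$ contains a nonconstant $J$-holomorphic sphere. A \emph{disc} is a $J$-holomorphic map $\Delta\to M$. Nonconstant discs exist by \cite{NW}. We use the following facts from \cite[Chapter 4]{MS}.
\begin{itemize}
\item Curves with locally uniformly bounded derivative are precompact in $C^\infty_{loc}$.
\item A $J$-holomorphic map $\C\to M$ of finite area extends to a sphere.
\item If there is no nonconstant sphere, then locally uniform area bounds imply locally uniform derivative bounds.
\item If a disc has finite area, then $(1-|z|)|u'|$ is bounded, by the mean value inequality.
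\end{itemize}

We begin with two lemmas. The first produces an infinitesimal deformation which increases the derivative at one point, and the second integrates it.

\begin{lemma}\label{field}
Let $u:\Sigma\to M$ be $J$-holomorphic, let $p\in\Sigma$, and let $\chi\in C^\infty_c(\Sigma)$ equal $1$ near $p$. Suppose that $\vp$ satisfies (\ref{wt}) on $\Sigma\setminus\{p\}$ and that $e^{-\vp}\ge c(1+|z-p|^{-4})$. Then there is a smooth section $V$ with
\begin{equation}\label{V}
DV=0,\qquad V=(z-p)X+O(|z-p|^2),
\end{equation}
and $\|V\|_0\le\|\chi(z-p)X\|_0+Cc^{-1/2}\|(z-p)\chi_{\b z}\|_\vp$.
\end{lemma}

\begin{proof}
Solve $DV_1=(z-p)\chi_{\b z}X$ by Theorem \ref{lin}(1). Then $V_1$ is smooth at $p$. Its $1$-jet there vanishes, because $|V_1|^2|z-p|^{-4}$ is integrable. Take $V=\chi(z-p)X-V_1$.
\end{proof}

For a disc $u$, put
\[
E(u)=\int_\Delta(1-|z|^2)\,u^*\omega,\qquad I(u)=\int_\Delta|z|^2\,u^*\omega .
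\]

\begin{lemma}\label{deform}
Let $u$ be a disc such that $(1-|z|)|u'|$ is bounded and $u'(p)\ne0$. Let $V\in L^2_0$ satisfy (\ref{V}), and fix $\ep>0$. Then for small $t>0$ there are discs $u_t$ such that, with $p_t=p/(1-\ep t)$,
\begin{equation}\label{gain}
|u_t'(p_t)|=(1-\ep t)(1+t+o(t))\,|u'(p)| .
\end{equation}
If $u$ has finite area, then also
\begin{equation}\label{cost}
E(u_t)\le E(u)+C_0\,t\,\|V\|_0\sqrt{I(u)}+o(t),
\end{equation}
where $C_0$ depends only on $M$.
\end{lemma}

\begin{proof}
Constants other than $C_0$ may depend on $u,V,\ep$. Take a Whitney cover of $\Delta$ by discs $\Delta_k$ with centres $z_k$ and radii $d_k/4$, where $d_k=1-|z_k|$. We choose it so that the halved discs still cover and the doubled discs have bounded overlap. After rescaling $\Delta_k$ to unit size, all derivatives of $u$ are bounded uniformly in $k$. Let $|U|_k$ be the $C^{1,1/2}$ norm of $U$, and $|h|'_k$ the $C^{0,1/2}$ norm of $d_kh$, on the rescaled disc. Set
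\[
\|U\|_*^2=\sum d_k^2|U|_k^2,\qquad\|h\|_{**}^2=\sum d_k^2|h|_k'^{\,2}.
\]
Interior Schauder estimates and Theorem \ref{lin}(2) give $\|V\|_*<\infty$ and $\|Gh\|_*\le C\|h\|_{**}$.

The map $\exp_u(U+\b U)$ is $J$-holomorphic exactly when $DU+Q(U)=0$. Here $Q$ is a smooth pointwise function of $(u,du,U,\n U)$, vanishing to second order in $(U,\n U)$. So for small norms,
\[
|Q(U)-Q(\tilde U)|'_k\le C(|U|_k+|\tilde U|_k)\,|U-\tilde U|_k .
\]
Let $\chi_t$ be a cut-off function with uniformly bounded rescaled derivatives, equal to $1$ for $|z|\le1-\ep t$ and to $0$ for $|z|\ge1-\ep t/2$. Call $k$ \emph{active} if $\Delta_k$ meets its support; then $d_k\ge ct$. Since $d_k|V|_k\to0$, the number $\mu_t=\max_{k\text{ active}}|tV|_k$ tends to $0$ with $t$.

If $\|W\|_*\le t\sqrt{\mu_t}$, then $|W|_k\le C\sqrt{\mu_t}$ for active $k$. On this ball the map
\[
W\longmapsto-G\big(\chi_tQ(tV+W)\big)
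\]
has Lipschitz constant at most $C\sqrt{\mu_t}$, and it sends $0$ to a point of norm at most $Ct\mu_t$. For small $t$ it therefore has a fixed point $W$, with $\|W\|_*=o(t)$.

Put $U=tV+W$. Then $f_t=\exp_u(U+\b U)$ is $J$-holomorphic for $|z|<1-\ep t$. Define $u_t(z)=f_t((1-\ep t)z)$. Near $p$ we have $W=o(t)$ in $C^1$, so (\ref{V}) gives (\ref{gain}).

The geodesic homotopy from $u$ to $f_t$ gives $f_t^*\omega-u^*\omega=d\lambda$, with $|\lambda|\le C_M|U|(|du|+|\n U|)$. The weight $1-|z|^2/(1-\ep t)^2$ is at most $1-|z|^2$, vanishes on $|z|=1-\ep t$, and has gradient at most $3|z|$. By Stokes' theorem,
\[
E(u_t)\le E(u)+3C_M\int_{|z|<1-\ep t}|z||U|\big(|du|+|\n U|\big)\,dm .
\]
By the Cauchy--Schwarz inequality, the term containing $du$ is at most $C_0(t\|V\|_0+o(t))\sqrt{I(u)}$. The other term is at most
\[
C\sum_{k\text{ active}}d_k|U|_k^2\le Ct\sum_{k\text{ active}}\frac t{d_k}\,d_k^2|V|_k^2+\frac Ct\|W\|_*^2 .
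\]
This is $o(t)$, by dominated convergence in the first sum.
\end{proof}

\begin{thm}\label{exist}
There is a nonconstant $J$-holomorphic map $\P^1\to M$.
\end{thm}

\begin{proof}
Suppose that there is none.

\textbf{Step 1.} \emph{The numbers $|u'(0)|$, for $u$ a disc, are unbounded.}

Otherwise $(1-|z|)|u'(z)|$ is bounded uniformly over all discs, and some disc $u$ maximizes $|u'(0)|$. Apply Lemma \ref{field} with $p=0$ and $\vp=4\log|z|$, and then Lemma \ref{deform} with $\ep=1/2$. This gives $|u_t'(0)|>|u'(0)|$, a contradiction.

\textbf{Step 2.} \emph{An extremal problem.}

For a large integer $j$, consider
\[
\Phi(u,p)=(1-2|p|)\,|u'(p)|\,(j-E(u)),\qquad E(u)\le j,\quad|p|\le\tfrac12 .
\]
As there are no spheres, the discs with $E\le j$ form a compact set in $C^\infty_{loc}$, on which $E$ is lower semicontinuous. So $\Phi$ attains a positive maximum at some $(u_j,p_j)$. Put
\[
\psi_j=1-2|p_j|,\qquad\rho_j=1/|u_j'(p_j)|,\qquad\Lambda_j=\psi_j/\rho_j .
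\]
For any fixed disc $f$ of finite area, $j\Lambda_j\ge|f'(0)|(j-E(f))$. Hence $\Lambda_j\to\infty$ by Step 1.

For $s<1$ close to $1$, the disc $u_j(sz)$ with the point $p_j/s$ has
\[
\Phi\ge(s-2|p_j|)\,\rho_j^{-1}\Big(j-E(u_j)+(s^{-2}-1)\int_{|z|<s}|z|^2u_j^*\omega\Big).
\]
Letting $s\to1$ and using maximality, we get
\[
2\psi_jI(u_j)\le j-E(u_j).
\]
In particular $u_j$ has finite area, so Lemma \ref{deform} applies to it.

Let $V\in L^2_0$ satisfy (\ref{V}) for $(u_j,p_j)$. Comparing with the discs of Lemma \ref{deform} gives
\[
1-\frac\ep{\psi_j}\le\frac{C_0\|V\|_0\sqrt{I(u_j)}}{j-E(u_j)} .
\]
Let $\ep\to0$ and combine the last two inequalities. We find that for every such $V$,
\begin{equation}\label{key}
I(u_j)\le C_0^2\,\psi_j^{-2}\,\|V\|_0^2 .
\end{equation}

\textbf{Step 3.} \emph{Rescaling.}

Put $v_j(\zeta)=u_j(p_j+\rho_j\zeta)$. Then $|v_j'(0)|=1$. Maximality in $p$ gives $|v_j'|\le2$ for $|\zeta|\le\Lambda_j/4$. A subsequence converges to a nonconstant $J$-holomorphic map $v:\C\to M$, and $v$ must have infinite area.

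We can therefore choose a smooth function $\nu$, compactly supported in $\{v'\ne0\}$, with $0\le\nu\le\frac\kappa4|v'|^2$ and $\int\nu\,dm=2\pi$. Define
\[
\vp(\zeta)=4\log|\zeta|-\frac2\pi\int\log|\zeta-w|\,\nu(w)\,dm(w).
\]
Then $\vp_{\zeta\b\zeta}=-\nu$ away from $0$, and $e^{-\vp}$ is comparable to $1+|\zeta|^{-4}$. For large $j$, (\ref{wt}) holds for $v_j$ on its whole domain minus $0$.

Lemma \ref{field}, with a fixed $\chi$, now gives solutions of (\ref{V}) whose $L^2$ norms in the variable $\zeta$ are bounded independently of $j$. In the variable $z$ they satisfy $\|V\|_0\le C\rho_j$. By (\ref{key}),
\begin{equation}\label{moment}
\int|p_j+\rho_j\zeta|^2\,v_j^*\omega=I(u_j)\le C\rho_j^2/\psi_j^2=C\Lambda_j^{-2}.
\end{equation}
Since $v$ is nonconstant and $\rho_j\to0$, this forces $p_j\to0$. So $\psi_j\to1$, and (\ref{moment}) gives
\[
\int|\zeta+p_j/\rho_j|^2\,v_j^*\omega\le C .
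\]
The weight in this integral is at least $1$ outside a disc of radius $1$. Together with $|v_j'|\le2$, this bounds the area of $v_j$ on $|\zeta|\le\Lambda_j/4$ independently of $j$. Thus $v$ has finite area, a contradiction.
\end{proof}

\section{Spheres of Least Area}

In this section we determine the degree of the spheres of least area, and use those through one point to parametrize $M$ by $\P^n$.

By Theorem \ref{exist} and Gromov compactness \cite[Chapter 5]{MS}, there is a least area among nonconstant $J$-holomorphic spheres. Condition (\ref{hyp}) is scale invariant, so we may assume that this area is $2\pi$. Let $\M$ be the space of $J$-holomorphic maps $u:\C\cup\{\infty\}\to M$ of area $2\pi$. These maps are simple and cannot bubble. Hence $PSL_2(\C)$ acts freely and properly on $\M$, with compact quotient. Put $\ev_z(u)=u(z)$ and
\[
\M_x=\{u\in\M:u(\infty)=x\},\qquad\M_{x,y}=\{u\in\M_x:u(0)=y\}.
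\]

\begin{lemma}\label{reg}
The space $\M$ is a manifold, of dimension $2n+2c_1(u)$ near $u$, and $(\ev_0,\ev_\infty)$ is a submersion. The form
\begin{equation}\label{Om}
\Omega_\alpha=\int_\C(\ev_z^*\omega)\,|z|^{-2\alpha}dm(z)
\end{equation}
is symplectic on $\M_x$ for $0<\alpha<1$, and on $\M_{x,y}$ for $\alpha=1$.
\end{lemma}

\begin{proof}
We apply Theorem \ref{lin} on $\Sigma=\C^*$ with $\vp=2\alpha\log|z|$. In the coordinate $\zeta=1/z$, the measure $e^{-\vp}dm$ becomes $|\zeta|^{2\alpha-4}dm(\zeta)$. So for $0<\alpha<1$ the space $\mathcal K$ consists of the smooth solutions on $\P^1$ that vanish at $\infty$. For $\alpha=1$ it consists of those that vanish at both $0$ and $\infty$.

Take $\alpha=1$ in Theorem \ref{lin}(1). If $h$ is smooth and compactly supported in $\{z\in\C^*:X\ne0\}$, then $h=DV$ for a smooth $V$ with $V(0)=V(\infty)=0$. Such $h$ are dense in $L^4$. The operator $D$ on $W^{1,4}$ sections vanishing at $0$ and $\infty$ is Fredholm, so it is onto. The first assertion follows from the implicit function theorem and the Riemann--Roch theorem \cite[Chapter 3]{MS}.

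On $\M_x$, the form $\ev_z^*\omega$ and its derivatives are $O(|z|^{-2})$ as $z\to\infty$, locally uniformly. On $\M_{x,y}$ they are also $O(|z|^2)$ as $z\to0$. So (\ref{Om}) defines a smooth closed form. It equals $2(iV,W)_\vp$ on the tangent space $\mathcal K$, and so it is nondegenerate by Theorem \ref{lin}(3).
\end{proof}

Let $t\in\C^*$ act by $u\mapsto u(\cdot/t)$. The generators of the dilations and of the rotations are $P=-zX$ and $P'=-izX$. We have
\begin{equation}\label{hom}
t^*\Omega_\alpha=|t|^{2-2\alpha}\Omega_\alpha,\qquad
K_\alpha:=\Omega_\alpha(P,P')=\int_\C|z|^{2-2\alpha}u^*\omega>0 .
\end{equation}
The next proposition is the substitute for bend-and-break.

\begin{prop}\label{bb}
Every $u\in\M$ is an immersion with $c_1(u)=n+1$.
\end{prop}

\begin{proof}
Reparametrize so that $x=u(\infty)$ and $y=u(0)$ differ. Let $\mathcal Z$ be the component of $\M_{x,y}$ containing $u$. It has dimension $2k+2$, where $k=c_1(u)-n-1$, and $k\ge0$ because $P,P'$ are tangent to it. The quotient $\mathcal Z/\R_+$ is compact. Indeed $\M/PSL_2(\C)$ is compact, and the two marked points cannot collide in a limit, since $x\ne y$.

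The form $\Omega_1$ is exact on $\mathcal Z$. For $|z|\le1$, join $\ev_z$ to the constant map $\ev_0$ along the radius from $z$ to $0$. For $|z|>1$, join it to $\ev_\infty$ along the radius from $z$ to $\infty$. The homotopy formula gives $\ev_z^*\omega=d\lambda_z$, where $\lambda_z$ and its derivatives are $O(\min(|z|^2,|z|^{-2}))$, locally uniformly on $\mathcal Z$. Then $\lambda=\int\lambda_z|z|^{-2}dm$ is a rotation invariant primitive of $\Omega_1$.

The function $\mu=\lambda(P')$ satisfies $d\mu=-\iota_{P'}\Omega_1$, so $d\mu(P)=K_1=2\pi$. Hence $\mathcal Y=\mu^{-1}(0)\cong\mathcal Z/\R_+$ is a closed manifold of dimension $2k+1$, and the kernel of $\Omega_1|_{\mathcal Y}$ is spanned by $P'$.

By (\ref{hom}), the $1$-form $\theta=\iota_P\Omega_1$ is closed and $\theta(P')=2\pi$. Thus $\theta\wedge\Omega_1^k$ is a volume form on $\mathcal Y$. If $k\ge1$, it equals $-d(\theta\wedge\lambda\wedge\Omega_1^{k-1})$, which contradicts Stokes' theorem. So $k=0$.

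It follows that for every $u\in\M$, the solutions of $DV=0$ vanishing at $0$ and $\infty$ are exactly the multiples of $zX$. If $X(0)=0$, then $X$ would be another such solution. Any point can be moved to $0$, so $u$ is an immersion.
\end{proof}

Fix a point $x$ with $\M_x\neq\emptyset$ and a component $\N$ of $\M_x$. Identify $T'_x$ with $\C^n$. Write the points of $\P^n$ as $[\xi:w]$ with $\xi\in\C^n$, and let $o=[0:1]$.

\begin{thm}\label{F}
There is a $C^1$ diffeomorphism $F:\P^n\to M$, smooth away from $o$, such that $F(o)=x$ and $dF_o$ is complex linear. Moreover, the map
\begin{equation}\label{coord}
(\C^n\setminus0)\times\C\to\N,\qquad(\xi,b)\longmapsto\big(z\mapsto F([\xi:b+z])\big)
\end{equation}
is a diffeomorphism. Under it, $\C^*$ acts on $(\xi,b)$ by scalar multiplication.
\end{thm}

\begin{proof}
For $u\in\N$, let $\xi(u)\in\C^n\setminus0$ be the derivative of $u(1/\zeta)$ at $\zeta=0$. It is invariant under translations of $z$, and $\xi(u(\cdot/t))=t\xi(u)$.

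We claim that $\xi$ is a submersion. Let $v\in\C^n$. Choose a section $V_0$, supported near $\infty$, which near $\zeta=0$ has the form $v\zeta+v_1\zeta\b\zeta+v_2\b\zeta^2$ in a local frame. We can choose $v_1,v_2$ so that the form $DV_0\,d\b z$ vanishes to second order at $\zeta=0$. As $u$ is an immersion, $|DV_0|/|X|=O(|z|^{-2})$. Theorem \ref{lin}(1), with $\Sigma=\C$ and $\vp=0$, gives $V_1\in L^2(\C)$ with $DV_1=DV_0$. Then $V=V_0-V_1$ is a smooth solution on $\P^1$. Since $|V_1|^2|\zeta|^{-4}$ is integrable in $\zeta$, we have $V=v\zeta+O(|\zeta|^2)$. So $d\xi(V)=v$, which proves the claim.

By Proposition \ref{bb}, the quotient of $\N$ by the affine group of $\C$ is a closed connected manifold of dimension $2n-2$. The map from it to $\P^{n-1}$ induced by $\xi$ is a local diffeomorphism. It is therefore a covering, and hence a diffeomorphism.

The bundle $\N/\C^*\to\P^{n-1}$ has fibre $\C$, so it has a smooth section. This yields a smooth family $u_\xi\in\N$ with $\xi(u_\xi)=\xi$ and $u_{t\xi}(tw)=u_\xi(w)$. Define
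\[
F([\xi:w])=u_\xi(w),\qquad F(o)=x .
\]
Then (\ref{coord}) is an equivariant diffeomorphism. Since $\ev_0$ is a submersion on $\N$, the map $F$ is a local diffeomorphism away from $o$.

For $|e|=1$ and small $\tau\ge0$, we have $F([\tau e:1])=u_e(1/\tau)$. In a chart at $x$ whose differential is our identification, this equals $\tau e+\tau^2H(e,\tau)$ with $H$ smooth. So $F$ is $C^1$ at $o$, and $dF_o$ is the identity of $\C^n$.

Thus $F$ is a covering map. Its deck transformations fix the nonzero class $F^*[\omega]$, so they act trivially on $H^*(\P^n,\R)$. By the Lefschetz theorem each of them has a fixed point. Hence $F$ is bijective.
\end{proof}

\section{The Proofs of Theorems \ref{main} and \ref{pinch}}

Let $\sigma=F^*\omega$, and let $J_0$ denote the standard complex structure. The form $\sigma$ is continuous on $\P^n$, positive on every line through $o$, and tames $J_0$ at $o$. We will deform it to $\omega_{FS}$. The next proposition does this away from $o$, with control near $o$. From now on $\zeta=\xi/w\in\C^n$ denotes the affine coordinate at $o$.

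\begin{prop}\label{path}
There are $\alpha_0\in(0,1)$ and a family $\omega_\alpha$, $\alpha_0\le\alpha\le1$, of symplectic forms on $\P^n\setminus\{o\}$, continuous in $C^0_{loc}$, with the following properties.
\begin{enumerate}
\item $\omega_1=\sigma$.
\item $\omega_{\alpha_0}$ tames $J_0$.
\item On a punctured ball around $o$, and with a radius and constants independent of $\alpha$,
\[
\omega_\alpha(U,J_0U)\ge c|U|^2,\qquad|\omega_\alpha|\le C\log(1/|\zeta|).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use the coordinates $(\xi,b)$ on $\N$, so that $\N/\C^*=\P^n\setminus\{o\}$ and $P'=J_0P$. For $0<\alpha<1$, put $\theta=\iota_P\Omega_\alpha$ and $\theta'=\iota_{P'}\Omega_\alpha$. By (\ref{hom}), $d\theta=(2-2\alpha)\Omega_\alpha$ and $dK_\alpha=-(2-2\alpha)\theta'$. Hence
\begin{equation}\label{red}
\omega_\alpha:=d\Big(\frac\theta{K_\alpha}\Big)=\frac{2-2\alpha}{K_\alpha}\Big(\Omega_\alpha-\frac{\theta\wedge\theta'}{K_\alpha}\Big).
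\end{equation}
This form is $\C^*$-invariant, and its kernel is spanned by $P$ and $P'$. So it descends to a symplectic form on $\P^n\setminus\{o\}$.

As $\alpha\to1$, we have $K_\alpha\to2\pi$ and $(2-2\alpha)\Omega_\alpha\to2\pi\ev_0^*\omega$. The forms $\theta,\theta'$ stay locally bounded, because $P=-zX$ vanishes at $z=0$. So $\omega_\alpha\to\sigma$, which is (1).

\textbf{Step 1.} \emph{A criterion for taming.}

We work at a point with $|\xi|=1$. Let $V=(s\xi+\nu,\dot b)$ be a tangent vector, where $\nu\perp\xi$. Let $V_z$ be its image at $[\xi:w]$, where $w=b+z$. In the Fubini--Study metric,
\begin{equation}\label{FS}
|V_z|^2=\frac{|\nu|^2}{1+|w|^2}+\frac{|\dot b-sw|^2}{(1+|w|^2)^2}.
\end{equation}
The first term is the squared length of the component $V_z^\perp$ normal to the line through $o$. Put
\[
\|V\|^2=\int_\C|V_z|^2|z|^{-2\alpha}dm,\qquad
m_r=\int_{|w|\le r}\frac{|w-b|^{-2\alpha}}{1+|w|^2}\,dm .
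\]
The form $\sigma$ tames $J_0$ near $o$ and is positive on the lines through $o$. By compactness, there are $r\ge1$ and $c_1,C_1>0$ such that
\[
\sigma(U,J_0U)\ge2c_1|U|^2-C_1\mathbf 1_{\{|w|\le r\}}|U^\perp|^2 .
\]
Hence $\Omega_\alpha(V,J_0V)\ge2c_1\|V\|^2-C_1|\nu|^2m_r$, while $\|V\|^2\ge|\nu|^2m_\infty$. Therefore
\begin{equation}\label{tame}
\Omega_\alpha(V,J_0V)\ge c_1\|V\|^2\quad\text{whenever}\quad C_1m_r\le c_1m_\infty .
\end{equation}

Let $\ell=\max(2,|b|)$. Integrating separately over $|w|\le\ell$ and $|w|\ge\ell$ gives
\[
m_\infty\ge c\,\ell^{-2\alpha}(\log\ell+1/\alpha).
\]
On the other hand, $m_r\le C\ell^{-2\alpha}$ if $|b|\ge2r$ or $\alpha\le1/2$. So we can fix $\alpha_0\le1/2$ and $b_0\ge2r$ such that the criterion in (\ref{tame}) holds in two cases: for all $b$ when $\alpha=\alpha_0$, and for all $\alpha$ when $|b|\ge b_0$.

\textbf{Step 2.} \emph{Passing to the quotient.}

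Define a Hermitian metric on $\P^n\setminus\{o\}$ by
\[
h_\alpha(V)=(1-\alpha)\,\|P\|^{-2}\min_{\lambda\in\C}\|V+\lambda P\|^2 .
\]
We have $|\Omega_\alpha(V,W)|\le C\|V\|\|W\|$, and $K_\alpha$ is comparable to $\|P\|^2$. So (\ref{red}) shows that $\omega_\alpha$ is bounded with respect to $h_\alpha$, uniformly in $\alpha$.

Since $K_\alpha>0$, we can add a complex multiple of $P$ to $V$ to make it orthogonal to $\C P$ for the $(1,1)$-part of $\Omega_\alpha$. Then $\theta'(V)=\theta(J_0V)$ and $\theta'(J_0V)=-\theta(V)$. It follows that
\[
(\theta\wedge\theta')(V,J_0V)=-\theta(V)^2-\theta(J_0V)^2\le0 .
\]
By (\ref{red}), $\omega_\alpha(V,J_0V)\ge c\,h_\alpha(V)$ wherever the criterion in (\ref{tame}) holds. This proves (2).

\textbf{Step 3.} \emph{The metric $h_\alpha$ near $o$.}

Let $\alpha_0\le\alpha<1$ and $|b|\ge b_0$. Represent a tangent vector of $\P^n$ by $V=(\dot\xi,0)$, where $\dot\xi=s\xi+\nu$. In the coordinate $\zeta$, its length is $|\dot\xi|/|b|$, and $|\zeta|=1/|b|$. By (\ref{FS}),
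\[
\|P\|^2=\int_\C\frac{|w-b|^{2-2\alpha}}{(1+|w|^2)^2}\,dm
\]
is comparable to $|b|^{2-2\alpha}$.

For the upper bound, split $\C$ into the disc $|w-b|\le|b|/2$, the rest of the disc $|w|\le2|b|$, and the region $|w|\ge2|b|$. This gives
\[
\|V\|^2\le|\dot\xi|^2m_\infty\le C|\dot\xi|^2|b|^{-2\alpha}\Big(\frac1{1-\alpha}+\log|b|\Big).
\]

For the lower bound, use only the disc $|z|\le|b|/2$, where $1+|w|^2$ is comparable to $|b|^2$. For $V+\lambda P$, the second numerator in (\ref{FS}) is $|sb+(s+\lambda)z|^2$. Its mean over each circle $|z|=\text{const}$ is at least $|sb|^2$. Hence
\[
\|V+\lambda P\|^2\ge c\,|\dot\xi|^2|b|^{-2\alpha}/(1-\alpha).
\]
Altogether,
\[
c\,|\dot\xi|^2|b|^{-2}\le h_\alpha(V)\le C|\dot\xi|^2|b|^{-2}\log|b| .
\]
With Step 2 this gives (3) for $\alpha<1$, and the case $\alpha=1$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first remove the singularity of $\omega_\alpha$ at $o$. Let $\omega_e$ be the Euclidean K\"ahler form in the coordinate $\zeta$, and put $\gamma=\omega_\alpha-\omega_e$. On the punctured ball of Proposition \ref{path}(3), set
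\[
\lambda_\alpha(\zeta)=\int_0^1t\,\iota_\zeta\gamma(t\zeta)\,dt .
\]
The pull-back of $\gamma$ under $\zeta\mapsto t\zeta$ tends to $0$ locally uniformly as $t\to0$. So $d\lambda_\alpha=\gamma$ as currents. The form $\lambda_\alpha$ is continuous in $(\alpha,\zeta)$, and $|\lambda_\alpha|\le C|\zeta|\log(1/|\zeta|)$.

The integral $\int_0d\tau/(\tau\log(1/\tau))$ diverges. So for any $\ep>0$ there is a cut-off function $\chi$, supported in the ball and equal to $1$ near $o$, with $|d\chi|\le\ep/(|\zeta|\log(1/|\zeta|))$. Put
\[
\hat\omega_\alpha=\omega_\alpha-d(\chi\lambda_\alpha)=(1-\chi)\omega_\alpha+\chi\omega_e-d\chi\wedge\lambda_\alpha .
\]
For small $\ep$, this form tames $J_0$ on the ball for every $\alpha$, and it equals $\omega_\alpha$ outside the ball.

We now have a path from $\sigma$ to $\omega_{FS}$ in three pieces:
\begin{itemize}
\item the segment from $\sigma$ to $\hat\omega_1$, two forms which tame $J_0$ on the ball and agree outside it;
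\item the family $\hat\omega_\alpha$, with $\alpha$ running from $1$ to $\alpha_0$;
\item the segment from $\hat\omega_{\alpha_0}$ to $\omega_{FS}$, two forms which tame $J_0$ everywhere.
\end{itemize}
This is a $C^0$-continuous path of continuous nondegenerate $2$-forms on $\P^n$, each closed as a current.

Every such form is a uniform limit of smooth closed forms. Also, $F$ can be approximated in $C^1$ by a smooth diffeomorphism $\tilde F$. Nondegeneracy is open in $C^0$, so there is a piecewise linear path of smooth symplectic forms from $\tilde F^*\omega$ to $\omega_{FS}$. Their classes are positive multiples of $[\omega_{FS}]$, since $b_2(\P^n)=1$. After rescaling, the class is constant along the path, and Moser's theorem \cite{Mos} shows that $\tilde F^*\omega$ is isotopic to $c\,\omega_{FS}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pinch}]
We verify (\ref{kappa}) at each point. The pinching assumption forces $K_{\min}>0$.

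For $X,Y\in T'$, let $N=\beta_XY-\beta_YX$ be the $T''$-part of $[X,Y]$. By (\ref{ak}), $g(N,Z)=-B(Z,X,Y)$. Derivatives in $T''$-directions preserve $T'$, so
\[
R(X,Y,\b Y,\b X)=g(R(\b Y,\b X)X,Y)=-g(\n_{[\b Y,\b X]}X,Y)=B(\b N,X,Y)=-|N|^2 .
\]
This is an identity of Gray \cite{Gray}.

Let $X,Y$ be unit vectors, with corresponding real unit vectors $x,y$ as in Section 1, and put
\[
S=R(X,\b Y,Y,\b X)+R(X,Y,\b Y,\b X)=\frac12\sum_{x'\in\{x,Jx\}}\ \sum_{y'\in\{y,Jy\}}R(x',y',y',x').
\]
Then $S\ge(2-|\langle X,Y\rangle|^2)K_{\min}$. The first Bianchi identity gives
\begin{equation}\label{bian}
R(X,\b X,Y,\b Y)=R(X,\b Y,Y,\b X)-R(X,Y,\b Y,\b X)=S+2|N|^2 .
\end{equation}

If $X\perp Y$, then $x,Jx,y,Jy$ are orthonormal. Berger's inequality \cite{Ber} then bounds the left side of (\ref{bian}) by $\frac23(K_{\max}-K_{\min})$. Hence
\[
|N|^2\le m:=\tfrac13(K_{\max}-4K_{\min}).
\]
Since $B(Z,X,Y)$ is skew in $X,Y$, it follows that $|B(Z,X,Y)|^2\le m$ for all unit vectors $X,Y,Z$. So $|\beta_XY|^2\le m$ for all unit vectors $X,Y$. By (\ref{bian}),
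\[
\B(X,Y)\ge K_{\min}-2m=\tfrac13(11K_{\min}-2K_{\max})>0,
\]
and Theorem \ref{main} applies.
\end{proof}

\end{document}
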